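\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\G{\mathcal G}
\def\e{\varepsilon}\def\ind{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Cov}{Cov}

\title{Natural parametrization of shortest paths in critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that scaling limits of shortest open paths in critical site percolation on the triangular lattice have Minkowski content, in the dimension given by the chemical distance exponent. The content is a deterministic multiple of the limiting number of steps. The same identity holds for geodesics between typical points of a CLE$_6$ gasket.

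The main step is a law of large numbers that holds along all geodesics at once. It rests on a pattern theorem for open paths.

We also exhibit an annulus whose shortest crossing has no conformally invariant scaling limit.
\end{abstract}

\section{Introduction}

Schramm \cite[Problem 3.3]{Sch} asked how the length of the shortest crossing grows in critical planar percolation.

\DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently proved that on the triangular lattice, graph distances at scale $N$ are of order $q_N=N^{\beta+o(1)}$. They showed that after division by $q_N$ these distances converge to the CLE$_6$ metric of \cite{AMY,MY}. The exponent satisfies $1<\beta<4/3$ by \cite{AB,DHS}, and simulations give $\beta\approx1.13$.

A shortest path therefore leaves two things behind in the limit: a fractal curve, and a clock that records the number of steps. It is natural to ask whether the curve determines the clock. For loop-erased random walk and for the percolation interface it does, and the clock is Minkowski content \cite{LV,HLS}. This is called convergence in the natural parametrization. In this paper we identify the clock of the shortest path.

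Each site $x=x_1+x_2e^{i\pi/3}$, $(x_1,x_2)\in\Z^2$, is open or closed with probability $1/2$, independently. Put $\|x\|=\max(|x_1|,|x_2|)$, $B(x,r)=\{y:\|y-x\|\le r\}$ and $B(r)=B(0,r)$. Paths are self-avoiding and are viewed as polygonal curves. The number of edges of a path $\gamma$ is its \textbf{length} $\ell(\gamma)$.

The \textbf{geodesic} between two sites in a set $U$ is the shortest open path in $U$ joining them. Ties are broken lexicographically: of two shortest paths, we prefer the one that contains the first site of their symmetric difference. Let $\G(N)$ be the set of all geodesics in $B(4N)$ that are contained in $B(3N)$. It includes every geodesic of the whole lattice that stays in $B(3N)$.

For a planar set $\Gamma$, let $\Gamma^\e$ be its Euclidean $\e$-neighborhood. Its \textbf{Minkowski content} is
\[
\Cont(\Gamma)=\lim_{\e\to0}\e^{\beta-2}\area(\Gamma^\e),
\]
when the limit exists.

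\begin{theorem}[Natural parametrization]\label{t:natural}
There is a constant $\theta\in(0,\infty)$ with the following property. Choose $\gamma_N\in\G(N)$ in any measurable way, and put $T_N=\ell(\gamma_N)/q_N$ and $\Gamma_N(t)=\gamma_N(q_N(t\wedge T_N))/N$. Then $(T_N,\Gamma_N)$ is tight for uniform convergence, and every subsequential limit $(T,\Gamma)$ almost surely satisfies
\[
\Cont(\Gamma[s,t])=\theta\,(t-s)\qquad\text{for all }0\le s\le t\le T.
\]
\end{theorem}

The theorem remains true under conditioning on events of probability bounded below. For example, it applies to the shortest crossing of an annulus, given that a crossing exists. In the continuum, it says that distances can be read off from the Euclidean shapes of geodesics. The objects in the next statement are recalled in Theorem \ref{t:DMMY}.

\begin{theorem}[Geodesics in CLE$_6$]\label{t:cle}
Let $(X,d,\mu)$ be a gasket of CLE$_6$ in the unit rhombus, with its metric and measure. Almost surely on the event that $X$ does not touch the boundary, the following holds for $\mu\otimes\mu$-almost every $(u,v)$. All geodesics from $u$ to $v$ have the same image $\Gamma_{uv}$ in the plane, and
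\[
\Cont(\Gamma_{uv})=\theta\, d(u,v).
\]
\end{theorem}

Both theorems come from a discrete statement. For an integer $n\ge1$ define
\[
F_n(\gamma)=q_n\,n^{-2}\area(\gamma^n).
\]
This is an estimate of the length of $\gamma$ made from a picture at resolution $n$.

\begin{theorem}[Law of large numbers]\label{t:lln}
There are positive constants $\theta_n\to\theta$ such that for all $\delta,a>0$ and all $1\le n\le N$,
\begin{equation}\label{e:lln}
\P\Big(|F_n(\gamma)-\theta_n\ell(\gamma)|\le\delta\,(\ell(\gamma)+q_N)\text{ for all }\gamma\in\G(N)\Big)\ge1-C_{\delta,a}\,(n/N)^a .
\end{equation}
\end{theorem}

We prove \eqref{e:lln} in Section \ref{s:lln}. The convergence of $\theta_n$, and Theorems \ref{t:natural} and \ref{t:cle}, are proved in Section \ref{s:content}.

A geodesic selects its own environment, so different geodesics might a priori achieve different ratios $F_n/\ell$. We rule this out using \emph{bubbles}, which are closed circuits with two open sites. What a geodesic does in a bubble depends only on the configuration there. In Section \ref{s:bubbles} we show that however the bubbles are divided into two classes, one class cannot be avoided by any long open path. Dividing them by their ratio $F_n/\ell$ then forces the largest and smallest ratios to agree.

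The CLE$_6$ metric is conformally covariant \cite{MY}. On the basis of simulations, Pos\'e, Schrenk, Ara\'ujo and Herrmann \cite{PSAH} proposed that the shortest path is an SLE, and hence conformally \emph{invariant}. In Section \ref{s:notconf} we use our length estimates to show that conformal invariance fails.

\begin{theorem}[No conformal invariance]\label{t:notconf}
There is a bounded polygonal annulus $A$ with the following property. Condition on an open crossing between the boundary components of $NA$, and let $\gamma_N$ be a shortest one. Then no subsequential limit law of the sets $\gamma_N/N$ is invariant under the conformal automorphisms of $A$.
\end{theorem}

\medskip
\noindent\textbf{Related work.}
Lawler and Rezaei \cite{LR} proved that SLE has Minkowski content. Convergence in the natural parametrization is due to Lawler and Viklund \cite{LV} for loop-erased random walk. For the percolation interface it is due to Holden, Li and Sun \cite{HLS}, building on Garban, Pete and Schramm \cite{GPS}. These proofs use SLE Green's functions, which have no known counterpart for shortest paths.

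The closest results to ours are in \cite{AMY,MY,DMMY}. There the metric is constructed by minimizing a coarse-grained length afresh at each resolution, which does not give the content of a fixed geodesic. Miller and Yuan \cite{MY} bound distances at scale $\delta$ between $\delta^{\beta+o(1)}$ and $\delta^{\beta-o(1)}$. This controls the size of geodesics at the level of exponents. They also identify the Minkowski content of the whole gasket \cite{MY2}. To our knowledge, it was not known that geodesics have a content, or that their length is a function of their trace. For Liouville quantum gravity, Miller and Qian \cite{MQ} showed that geodesics are not SLE curves.

Several of our techniques are borrowed. Showing that two optimal constants coincide by improving one of them is the strategy of Gwynne and Miller \cite{GM}, also used in \cite{MY}. Those papers compare two metrics, whereas we compare two functionals of one path. Section \ref{s:bubbles} is in the spirit of Kesten's pattern theorem \cite{K} and of the enhancements of Aizenman and Grimmett \cite{AG}. It uses the faces of \cite{GPS}. Closed circuits with defects were used to study chemical distances by Damron, Hanson and Sosoe \cite{DHS}.

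\section{Preliminaries}

Rectangles are taken in the coordinates $(x_1,x_2)$. Planar distances and diameters refer to $\|\cdot\|$ unless we say otherwise. We omit integer parts. The constants $c,C>0$ may change from line to line.

Write $d_U(u,v)$ for the length of the shortest open path from $u$ to $v$ in $U$. For a path $P$, write $d_U(P)$ for this distance between its endpoints. Our tie-breaking rule is translation invariant, and a subpath of a geodesic in $U$ is again a geodesic in $U$. It is also a geodesic in any subset of $U$ that contains it.

We use the RSW and FKG inequalities freely, along with two other standard facts; see \cite{N,SW}.
\begin{itemize}
\item[(P1)] For fixed $\delta>0$, the maximal number of edge-disjoint monochromatic paths of diameter at least $\delta N$ in $B(N)$ has all moments bounded uniformly in $N$. This follows from the BK inequality and Menger's theorem.
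\item[(P2)] The probability of six disjoint arms from radius $r$ to radius $R$, not all of one color, is at most $C(r/R)^{5/2}$. The probability of three disjoint arms in a half-plane is at most $C(r/R)^2$.
\end{itemize}

The following theorem is our main input. Let $\Lambda_N=[0,N)^2$, and let $\alpha(N)$ be the one-arm probability to distance $N$.

\begin{theorem}[Theorem 1.1 and Corollary 1.2, \cite{DMMY}]\label{t:DMMY}
There are constants $q_N=N^{\beta+o(1)}$ such that the following holds for every $m$. Take the cluster of $\Lambda_N$, of either color, with the $m$th largest Euclidean diameter. Equip it with graph distance divided by $q_N$, counting measure divided by $N^2\alpha(N)$, and the embedding $\iota_N(x)=x/N$. Then it converges in law, in the Gromov--Hausdorff--Prokhorov-function topology, to the $m$th gasket $(X,d,\mu,\iota)$ of CLE$_6$ in the unit rhombus.
\end{theorem}

Here $(X,d)$ is a compact geodesic space and $\iota$ is a continuous map to the plane. The measure $\iota_*\mu$ is the gasket measure, which is nonzero and has no atoms. Convergence in this topology means that the spaces embed isometrically in a common space so that the sets converge in the Hausdorff sense, the measures converge weakly, and $\iota_N(x_N)\to\iota(x)$ whenever $x_N\to x$.

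\begin{lemma}\label{l:tight}
\begin{enumerate}
\item[(i)] If $N'/N\to\lambda\in(0,\infty)$ and $N\to\infty$, then $q_{N'}/q_N\to\lambda^\beta$. For every $b<\beta$ we have $q_N/q_s\ge c_b(N/s)^b$ for all $1\le s\le N$.
\item[(ii)] For all $\delta,\eta>0$ there is $M$ such that for every $N$ the following holds with probability at least $1-\eta$. Every open path $P\subset B(N)$ of diameter at least $\delta N$ satisfies $d_{B(N)}(P)\le Mq_N$ and $\ell(P)\ge q_N/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P1), the number of clusters of diameter at least $\delta N$ is uniformly integrable, so Theorem \ref{t:DMMY} can be summed over such clusters.

Let $g$ be a continuous $[0,1]$-valued function on compact sets. Suppose that it vanishes except on subsets of $[\frac18,\frac78]^2$ of diameter at least $\frac18$, and equals $1$ on subsets of $[\frac14,\frac34]^2$ of diameter at least $\frac14$. Define
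\[
\nu_{N'}(\cdot)=\E\sum_{\text{clusters }D}g(D/N')\,\ind\{\text{graph diameter of }D\in\cdot\}.
\]
Let $N'\le N$ and $N'/N\to\lambda$. The contributing clusters are clusters of both $\Lambda_{N'}$ and $\Lambda_N$. Hence $\nu_{N'}$ converges when rescaled by $q_{N'}$, and also when rescaled by $q_N$. Both limits are finite measures on $(0,\infty)$, they depend only on $\lambda$, and they are nonzero by RSW. So $q_{N'}/q_N$ has a positive finite limit depending only on $\lambda$. Thus $q$ is regularly varying, and its index must be $\beta$. The inequality in (i) is Potter's bound \cite{BGT}.

For (ii), convergence in Theorem \ref{t:DMMY} implies that the rescaled graph diameters are tight, and that the maps $\iota_N$ are equicontinuous in probability.
\end{proof}

Since $\beta>1$, we may take $b=1$, or some $b>1$, in (i). Applying (ii) and RSW to the shortest crossing from $B(N)$ to $\partial B(2N)$ gives
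\begin{equation}\label{e:exists}
\P\big(\ell(\gamma)\ge cq_N\text{ for some }\gamma\in\G(N)\big)\ge c.
\end{equation}

\section{Tail bounds for lengths and areas}

In this section we show that $F_n$ and $\ell$ are comparable along geodesics, and that $F_n$ is almost additive.

For a path $P$, let $\Sigma_s(P)$ be the set of $x\in s\Z^2$ such that $B(x,s)$ contains a site of $P$. This set is connected, where points of $s\Z^2$ at distance $s$ are neighbors. Deterministically,
\begin{equation}\label{e:boxes}
c\,q_s|\Sigma_s(P)|\le F_s(P)\le C\,q_s|\Sigma_s(P)|.
\end{equation}
A path of diameter at least $s$ can be cut into consecutive \textbf{$s$-pieces} with diameters in $[s,2s]$. To do this, cut whenever the diameter reaches $s$, and attach the remainder to the last piece. Assign each piece to a point $x\in\Sigma_s(P)$ within distance $s$ of its first site. The piece then lies in $B(x,3s)$.

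Consider families of edge-disjoint open paths $P_i\subset B(x,3s)$ of diameter at least $s$. Let $J(x,s)$ be the largest size of such a family, and let $Y(x,s)$ be the largest value of $\sum_id_{B(x,4s)}(P_i)$. Both are determined by $B(x,4s)$. Cutting into $s$-pieces gives
\begin{equation}\label{e:cut}
d_U(P)\le\sum_{x\in\Sigma_s(P)}Y(x,s)
\end{equation}
for every open path $P$ of diameter at least $s$, provided $U$ contains all sites within distance $5s$ of $P$. In the same way,
\begin{equation}\label{e:sub}
Y(0,N)\le\sum_{x\in s\Z^2\cap B(3N+s)}Y(x,s)\qquad\text{for }N\ge5s.
\end{equation}

Superpolynomial tail bounds for distances are proved in \cite{DMMY}. The version that we need can be recovered from tightness.

\begin{lemma}\label{l:Y}
All moments of $Y(0,s)/q_s$ are bounded uniformly in $s$.
\end{lemma}

\begin{proof}
Let $p(s,t)=\P(Y(0,s)>tq_s)$. By (P1) and Lemma \ref{l:tight}, $\sup_sp(s,t)\to0$ as $t\to\infty$. Fix $a\ge6$. Take an integer $K\ge600^2$ and put $M=49K^2$. We choose $K$ so large that $q_{Ks}\ge K^{1/2}q_s$ for all $s$, and $M(600K^{-1/2})^a\le1/2$.

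For $N=Ks$, the sum in \eqref{e:sub} has at most $M$ terms. At most $289$ of them are within distance $8s$ of the largest one. So if the sum exceeds $tq_N$, then either one term exceeds $tq_N/600$, or two terms at distance more than $8s$ both exceed $tq_N/(2M)$. Such terms are independent, and therefore
\begin{equation}\label{e:rec}
p(Ks,t)\le M\,p(s,tK^{1/2}/600)+M^2\,p(s,t/(2M))^2 .
\end{equation}

Let $\e=(2M^2(2M)^{2a})^{-1}$. Choose $t_0$ with $p(1,t_0)=0$ and $\sup_sp(s,t_0)\le\e(2M)^{-a}$. We claim that $p(K^j,t)\le\e(t_0/t)^a$ for all $j\ge0$ and $t\ge t_0$. For $t\le2Mt_0$ this holds by the choice of $t_0$. For larger $t$ it follows by induction on $j$, since each term in \eqref{e:rec} is at most $\frac\e2(t_0/t)^a$. Other values of $s$ are handled by one more application of \eqref{e:sub}, with a bounded number of terms.
\end{proof}

\begin{corollary}\label{c:mod}
For all $a,t>0$, with probability at least $1-C_at^{-a}$, every open path $P\subset B(7N/2)$ satisfies
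\[
d_{B(4N)}(P)\le t\,q_N(\diam P/N)^{1/2}.
\]
In particular, $\max_{\gamma\in\G(N)}\ell(\gamma)/q_N$ is tight.
\end{corollary}

\begin{proof}
We may assume $N\ge10$ and $a>4$. By Lemmas \ref{l:Y} and \ref{l:tight}(i), the probability that $Y(x,s)>ctq_N(s/N)^{1/2}$ for some $x\in s\Z^2\cap B(4N)$ is at most $Ct^{-a}(N/s)^{2-a/2}$. Sum this over dyadic $s\le N/10$. Then apply \eqref{e:cut} with the largest dyadic $s\le\min(\diam P,N/10)$, for which $|\Sigma_s(P)|$ is bounded.
\end{proof}

The next lemma is a version of the greedy lattice animal bounds of \cite{CGGK,M}.

\begin{lemma}\label{l:animal}
Let $W_x\ge0$, $x\in\Z^2$, be identically distributed with all moments finite. Suppose that any family of them at mutual distances more than $8$ is independent. Then for all $a>0$ and $K\ge1$, with probability at least $1-CK^{-a}$,
\[
\sum_{x\in\Sigma}W_x\le C_0\|W_0\|_4\,|\Sigma|+K^{3/4}\qquad\text{for every connected }\Sigma\subset B(4K).
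\]
The constant $C_0$ is absolute, and $C$ depends only on $a$ and on upper bounds for the moments.
\end{lemma}

\begin{proof}
We may assume that $K$ is large and that $W_x\le K^{1/2}$ throughout $B(4K)$. Let $w=\|W_0\|_4+K^{-2}$. There are $O(\log K)$ integers $j\ge0$ with $2^jw\le K^{1/2}$. For each of them, call $x$ heavy if $W_x>2^jw$. This has probability at most $16^{-j}$.

Tile $\Z^2$ by blocks of side $4^j$. The number $H$ of heavy points in any $m$ given blocks satisfies $\E e^H\le e^{Cm}$, by H\"older's inequality over the residue classes modulo $9$. There are at most $CK^2C^m$ connected sets of $m$ blocks that meet $B(4K)$. So outside an event of probability $CK^2e^{-\log^2K}$, each such set contains at most $Cm+\log^2K$ heavy points.

A connected set $\Sigma$ meets at most $C(4^{-j}|\Sigma|+1)$ blocks. Hence
\[
\sum_{x\in\Sigma}W_x\le w|\Sigma|+C\sum_j2^{j}w\big(4^{-j}|\Sigma|+\log^2K\big)\le C_0w|\Sigma|+CK^{1/2}\log^2K.\qedhere
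\]
\end{proof}

Put $p_0=(2C_0)^{-4}$. Suppose that each $x\in s\Z^2$ is declared good with probability at least $1-p_0$, by a translation invariant rule determined by $B(x,4s)$. Lemma \ref{l:animal} shows that with probability at least $1-C_a(s/N)^a$,
\begin{equation}\label{e:half}
\#\{\text{good }x\in\Sigma_s(P)\}\ge\tfrac12|\Sigma_s(P)|-(N/s)^{3/4}\qquad\text{for all paths }P\subset B(3N).
\end{equation}
The error term is harmless, since $(N/s)^{3/4}q_s\le C(s/N)^{1/4}q_N$.

Call $x\in s\Z^2$ \textbf{slow} if every open path in $B(x,3s)$ of diameter at least $s$ has length at least $c_0q_s$. By Lemma \ref{l:tight}, we can fix $c_0>0$ so that this has probability at least $1-p_0$ for all $s$.

\begin{lemma}\label{l:compare}
There is $C_1$ such that for all $\delta,a>0$ and $s\le N$, with probability at least $1-C_{\delta,a}(s/N)^a$, every open path $P\subset B(3N)$ satisfies
\[
d_{B(4N)}(P)\le C_1F_s(P)+\delta q_N,\qquad F_s(P)\le C_1\ell(P)+\delta q_N.
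\]
\end{lemma}

\begin{proof}
We may assume that $N/s$ is large. If $\diam P<s$, then $F_s(P)\le Cq_s\le\delta q_N$, and Corollary \ref{c:mod} with $t=(N/s)^{1/4}$ gives the first bound.

Now let $\diam P\ge s$. The first bound follows from \eqref{e:boxes}, \eqref{e:cut} and Lemma \ref{l:animal}, applied to $Y(x,s)/q_s$. For every $x\in\Sigma_s(P)$, the path $P$ has a subpath of diameter at least $s$ in $B(x,3s)$. Each edge lies in at most $49$ of these boxes. So $49\,\ell(P)$ is at least $c_0q_s$ times the number of slow points in $\Sigma_s(P)$. The second bound follows from \eqref{e:half}.
\end{proof}

The functional $F_n$ is subadditive under concatenation. The reverse inequality almost holds along geodesics.

\begin{lemma}\label{l:add}
For every $\eta>0$ there is $K$ such that for $r\ge Kn$ there is an event $E(0)$ of probability at least $1-\eta$, determined by $B(4r)$, whose translates $E(x)$ have the following property. Let $\gamma$ be a geodesic in $U$ with edge-disjoint subpaths $\gamma_i\subset B(x_i,3r)$. If $B(x_i,4r)\subset U$ and $E(x_i)$ holds for every $i$, then
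\[
F_n(\gamma)\ge\sum_i\big(F_n(\gamma_i)-\eta q_r\big).
\]
\end{lemma}

\begin{proof}
We choose constants $t,\kappa,c',\kappa',K$ in this order, so that each of the following has probability at least $1-\eta/4$. The event $E(0)$ is their intersection.
\begin{enumerate}
\item The bound of Corollary \ref{c:mod} holds with $N=r$. Given $t$, take $\kappa<1/10$ with $C_1t\kappa^{1/2}<\eta/4$.
\item Every open path in $B(3r)$ of diameter at least $\kappa r$ has length at least $c'q_r$. Given $c'$, take $\kappa'<\kappa/4$ with $t(2\kappa')^{1/2}<c'$.
\item Every open path $P\subset B(3r)$ has $F_n(P)\le C_1\ell(P)+\eta q_r/4$.
\item There is no $z\in n\Z^2\cap B(3r+n)$ with four open and two closed disjoint arms from $B(z,5n)$ to $\partial B(z,\kappa'r)$.
\end{enumerate}
The last two are likely for large $K$, by Lemma \ref{l:compare} and (P2).

Remove from $\gamma_i$ its shortest initial and final segments of diameter $\kappa r$, and call what remains $\gamma_i^\circ$. It may be empty. By 1 and 3, $F_n(\gamma_i)\le F_n(\gamma_i^\circ)+\eta q_r$. So it suffices to show that the $n$-neighborhoods of the $\gamma_i^\circ$ are disjoint.

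If they are not, there are sites $u\in\gamma_i^\circ$ and $v\in\gamma_j^\circ$, $i\ne j$, with $\|u-v\|\le4n$. Both lie in one of the boxes $B(z,5n)$ covered by condition 4 at $x_i$. Following $\gamma_i$ in both directions from $u$, and $\gamma_j$ in both directions from $v$, gives four disjoint open arms to $\partial B(z,\kappa'r)$. If $u$ and $v$ were not connected in $B(z,\kappa'r)$, there would also be two closed arms. So they are connected there, and $d_U(u,v)<c'q_r$ by 1. But the part of $\gamma$ between $u$ and $v$ contains a subpath of $\gamma_i$ of diameter at least $\kappa r$. This contradicts 2.
\end{proof}

\section{Unavoidable bubbles}\label{s:bubbles}

This section does not use lengths.

\begin{definition}
A \textbf{bubble} is a lattice circuit with exactly two open sites, together with the configuration in the closed region that it bounds. The two open sites are its \textbf{gates}. We require that they are not adjacent, and that they are joined by an open path in the region. The geodesic between them in the region is the \textbf{core}. The two closed arcs of the circuit are the \textbf{sides}, and the distance between the gates is the \textbf{span}.
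\end{definition}

When we say that a bubble meets a set, or lies in it, we refer to its region. Suppose that an open path has its endpoints outside a bubble and meets the interior. Then it enters through one gate and leaves through the other. If it is a geodesic in a set containing the bubble, it therefore contains the core.

\begin{proposition}[Pattern theorem]\label{p:pattern}
For every $p>0$ there are $\kappa>0$ and $R_0$ with the following property. Let $R\ge R_0$, and divide the bubbles into two translation invariant classes in any way. Then for one of the two classes, with probability at least $1-p$, every open path from $B(R)$ to $\partial B(2R)$ meets the interior of a bubble of that class which lies in $B(3R)$ and has span at least $\kappa R$.
\end{proposition}

No constant in this section depends on the division into classes. We start by building one bubble that can be wired to its surroundings. Let $H=[-5\rho,5\rho]\times[-\rho,\rho]$, and attach four handles to it:
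\begin{align*}
H_1&=[-5\rho,-4\rho]\times(\rho,3\rho],& H_2&=[-\rho,\rho]\times(\rho,3\rho],\\
H_3&=[4\rho,5\rho]\times(\rho,3\rho],& H_4&=[-\rho,\rho]\times[-3\rho,-\rho).
\end{align*}
The \emph{tip} of a handle is its side farthest from $H$.

\begin{lemma}\label{l:seed}
For all large $\rho$ there is a set $\mathcal S$ of configurations on $H$ with $\P(\mathcal S)\ge c$, such that each $\xi\in\mathcal S$ contains a bubble $\mathfrak b(\xi)$ of span at least $\rho$ with the following property. Given $\xi$, with probability at least $c$,
\begin{enumerate}
\item[(i)] an open path in $H\cup H_1\cup H_3$ joins the tips of $H_1$ and $H_3$;
\item[(ii)] closed paths in $H\cup H_2$ and $H\cup H_4$ join the tips of $H_2$ and $H_4$ to different sides of $\mathfrak b(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be the lowest open horizontal crossing of $H$. With probability at least $c$, it exists and stays below height $\rho/4$, there is a closed horizontal crossing $\sigma^-$ of $[-5\rho,5\rho]\times[-\rho,-\rho/2]$, and there is a closed vertical crossing of $[-\rho,\rho]\times[-3\rho,-\rho/2]$. These closed crossings meet, so both lie below $\lambda$.

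Condition on $\lambda$, the sites of $H$ below it, and $H_4$. The remaining sites are unbiased. By RSW and FKG, with probability at least $c$ they contain
\begin{itemize}
\item closed paths from the top of $H$ to neighbors of sites $u,v\in\lambda$, in the vertical strips over $[-3\rho,-2\rho]$ and $[2\rho,3\rho]$;
\item a closed horizontal crossing $\sigma^+$ of $[-3\rho,3\rho]\times[\rho/2,\rho]$, and a closed vertical crossing of $[-\rho,\rho]\times[\rho/2,3\rho]$;
\item open paths from the tips of $H_1$ and $H_3$ to $\lambda$, in the strips over $[-5\rho,-4\rho]$ and $[4\rho,5\rho]$.
\end{itemize}

Since $\lambda$ is lowest, $u$ and $v$ also have neighbors joined to the bottom of $H$ by closed paths, and these paths meet $\sigma^-$. So $u$ and $v$ are joined by a closed arc above $\lambda$ that meets $\sigma^+$, and by a closed arc below $\lambda$ that is connected to $\sigma^-$. These arcs form a bubble in $H$ with gates $u,v$.

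Choose all the paths inside $H$ by a fixed rule, so that the bubble is a function $\mathfrak b(\xi)$ of the configuration on $H$. The two vertical crossings meet every possible choice of $\sigma^\pm$. Hence with probability at least some $c'>0$, the bubble exists and (i) and (ii) hold. Let $\mathcal S$ be the set of $\xi$ for which the conditional probability of this is at least $c'/2$.
\end{proof}

For a scale $r$, put $\rho=r/100$. One of the two classes contains $\mathfrak b(\xi)$ for at least half of $\mathcal S$. We call it the \textbf{class of the scale} $r$.

Next we recall the faces of \cite[Section 2]{GPS}. Reveal all sites on and outside $\partial B(z,2r)$. Then follow each interface inward from $\partial B(z,2r)$, until it returns there or reaches $B(z,r)$. Let $\Omega\supset B(z,r)$ be the component of unrevealed sites containing $z$. Given the sites outside $\Omega$, the sites in $\Omega$ are unbiased.

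If no interface crosses the annulus, $\Omega$ is surrounded by a monochromatic circuit. Otherwise it is surrounded by monochromatic paths of alternating colors, called \textbf{faces}. Consecutive faces meet at the inner endpoints of the crossing interfaces.

Call $(z,r)$ \textbf{separated} if these endpoints and the corners of $B(z,r)$ are at mutual distances at least $\delta_0r$. This event is determined by the annulus. By RSW, an endpoint within $\delta_0^{1/2}r$ of a corner is unlikely for small $\delta_0$. Two nearby endpoints elsewhere produce three arms in a half-plane, which by (P2) has total probability $O(\delta_0^{1/2})$. So we can fix $\delta_0$ such that for large $r$,
\begin{equation}\label{e:sep}
\P\big((z,r)\text{ is not separated}\big)\le2^{-24}.
\end{equation}

\begin{lemma}\label{l:glue}
Let $r$ be large, and condition on $\Omega$ and the sites outside it. Suppose that $(z,r)$ is separated and that $f,f'$ are distinct closed faces. Then with conditional probability at least $c$,
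\begin{enumerate}
\item[(i)] no closed path in $\Omega$ joins two distinct closed faces;
\item[(ii)] $B(z,r)$ contains two bubbles of the class of $r$, with spans at least $r/100$ and at distance at least $r/20$ from each other. Each has one side joined to $f$ and the other joined to $f'$ by closed paths in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place two copies of $H$, with handles, at $z\pm(10\rho,0)$. With probability at least $c$, both carry configurations from $\mathcal S$ whose bubbles are of the class of $r$. Condition on these two configurations.

The faces $f,f'$ split the open faces into two nonempty groups. Name them so that the clockwise order is: left group, $f$, right group, $f'$. Draw five disjoint systems of corridors in $B(z,r)$, avoiding both copies of $H$:
\begin{itemize}
\item an open system joining $H_1$ of the left copy to all faces of the left group;
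\item an open corridor joining $H_3$ of the left copy to $H_1$ of the right copy;
\item an open system joining $H_3$ of the right copy to all faces of the right group;
\item a closed system joining both handles $H_2$ to $f$;
\item a closed system joining both handles $H_4$ to $f'$.
\end{itemize}
Here a corridor to a face ends on the arc of $\partial B(z,r)$ between the endpoints of that face. The cyclic orders match, so the systems can be drawn disjointly. By separation, they can be made from a bounded number of rectangles with sides at least $cr$.

The parts of $\Omega$ between different faces and their arcs are disjoint. A path that enters such a part and circles an endpoint of the arc, at distance of order $\delta_0r$, must hit the face. So each corridor can be continued to its face at a constant RSW cost. It is attached to its handle by a transversal crossing of the handle.

Ask for all these crossings, and for the events of Lemma \ref{l:seed} in both copies. The open requirements are increasing, the closed ones are decreasing, and the two kinds use disjoint sets of sites. By FKG, all hold with probability at least $c$. This gives (ii). It also connects all the open faces through $\Omega$, which gives (i).
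\end{proof}

Let $Q\subset B(3R)$ be a rectangle. A bubble in $Q$ \textbf{links} two distinct closed clusters of $Q$ if it has one side in each.

\begin{lemma}\label{l:link}
For all $\eta>0$ and $\sigma\in(0,1/100]$ there is $\sigma'\in(0,\sigma)$ such that the following holds for large $R$. Suppose that at least half of the scales
\begin{equation}\label{e:scales}
r\in\{4^k:k\in\Z\}\cap[10\sigma'R,\sigma R/10]
\end{equation}
have class $i$. Then with probability at least $1-\eta$, the following is true of any two distinct closed clusters of $Q$ with diameters at least $\sigma R$. If they come within $\sigma'R$ of each other at a point at distance at least $\sigma R$ from $\partial Q$, then they are linked by a bubble of class $i$ and span at least $\sigma'R/10$.
\end{lemma}

\begin{proof}
In this proof, a \emph{link} is a linking bubble of class $i$ and span at least $\sigma'R/10$. Let $\mathcal A$ be the event that the conclusion fails, and let $m$ be the number of scales in \eqref{e:scales}. We will modify a configuration in $\mathcal A$ at any one of order $m$ scales, in such a way that the scale can be recovered afterwards.

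\medskip\noindent\textbf{Many scales are available.}
For $y\in\sigma'R\,\Z^2\cap B(3R)$, let $z_r(y)$ be a nearest point of $(r/4)\Z^2$. For fixed $y$, the annuli of the pairs $(z_r(y),r)$ are disjoint. By \eqref{e:sep}, the probability that at least $m/4$ of them are not separated is at most $2^m2^{-6m}$. There are at most $C\sigma^{-2}16^m$ points $y$. So outside an event $\mathcal N$ of probability $C\sigma^{-2}2^{-m}$, every $y$ has at least $m/4$ separated scales of class $i$.

Now take $r$ of class $i$ and $z\in(r/4)\Z^2$ with $B(z,2r)\subset Q$. Let $\mathcal A_{z,r}$ be the event that $(z,r)$ is separated, and that two closed clusters of $Q$ with diameters at least $\sigma R$ meet $B(z,r)$ and have no link. Taking $y$ close to the point of near contact, we get
\begin{equation}\label{e:many}
\frac m4\,\P(\mathcal A\setminus\mathcal N)\le\sum_{z,r}\P(\mathcal A_{z,r}).
\end{equation}

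\medskip\noindent\textbf{Resampling.}
On $\mathcal A_{z,r}$, each of the two clusters contains a path from $B(z,r)$ to distance $\sigma R/2$ from $z$. This path leaves $\Omega$ for the last time through a closed face. So there are closed faces $f,f'$ whose clusters $D,D'$ in $Q\setminus\Omega$ are distinct and have diameters at least $\sigma R/4$. Moreover, no link disjoint from $B(z,2r)$ has one side in $D$ and the other in $D'$. These properties, and separation, are determined by the sites outside $\Omega$.

Whenever they hold, apply Lemma \ref{l:glue} to $f,f'$. By part (i), the clusters of $Q$ containing $D$ and $D'$ are distinct, and they agree with $D$ and $D'$ outside $\Omega$. Together with part (ii), this shows that they have the following property:
\begin{itemize}
\item[$(*_{z,r})$] all their links meet $B(z,2r)$, and two of their links lie in $B(z,r)$ at distance at least $r/20$ from each other.
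\end{itemize}
Hence $\P(\mathcal A_{z,r})$ is at most $C$ times the probability that some pair of closed clusters of $Q$, with diameters at least $\sigma R/4$, satisfies $(*_{z,r})$.

\medskip\noindent\textbf{Counting.}
Suppose that one pair satisfies both $(*_{z,r})$ and $(*_{z',r'})$. Then two links in $B(z,r)$ at distance at least $r/20$ both meet $B(z',2r')$. So $r\le80r'$ and $\|z-z'\|\le r+2r'$. By symmetry, $r'\le80r$. Thus each pair satisfies $(*_{z,r})$ for a bounded number of $(z,r)$.

By (P1), the expected number of pairs is at most $C(\sigma)$. So \eqref{e:many} gives
\[
\P(\mathcal A)\le C(\sigma)/m+C\sigma^{-2}2^{-m}.
\]
This is less than $\eta$ when $\sigma'$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pattern}]
A path from $B(R)$ to $\partial B(2R)$ crosses $[R,2R]\times[-2R,2R]$, or one of three similar rectangles, in the short direction. We treat the first. The choices below are the same for all four. Let
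\[
Q=[R,2R]\times[-3R,3R],\qquad Q_0=[\tfrac54R,\tfrac74R]\times[-\tfrac52R,\tfrac52R].
\]
By (P1), Menger's theorem and duality, there is $M$ such that with probability at least $1-p/8$ some vertical crossing $\zeta$ of $Q_0$ has at most $M$ open sites.

Apply Lemma \ref{l:link} repeatedly, with $\eta=p/(8(2M+3))$. Start from $\sigma_0=1/100$, let $\sigma_j'$ be the number given for $\sigma=\sigma_j$, and put $\sigma_{j+1}=\sigma_j'/(4M+4)$. Each index $j=0,\dots,2M+2$ has a majority class among its scales \eqref{e:scales}. Choose $M+2$ indices with the same majority class $i$. With probability at least $1-p/8$, the conclusion of the lemma holds for all of them.

The closed sites of $\zeta$ form at most $M+1$ arcs. So for one of the chosen indices $j$, no arc has diameter in $[\sigma_{j+1}R,\sigma_jR)$. Call an arc long if its diameter is at least $\sigma_jR$. Consecutive long arcs are within distance
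\[
(M+1)(\sigma_{j+1}R+2)\le\sigma_j'R
\]
of each other. The first and last are within this distance of the top and bottom of $Q_0$. Therefore the clusters of consecutive long arcs are either equal, or linked by a bubble of class $i$.

It follows that there is a continuous curve in $Q$ from height $2R$ to height $-2R$, made of closed paths and of arcs across the interiors of these bubbles. An open horizontal crossing of $[R,2R]\times[-2R,2R]$ meets this curve, and can only do so in the interior of a bubble. The proposition follows with $\kappa=\sigma'_{2M+2}/10$.
\end{proof}

\section{The law of large numbers}\label{s:lln}

We first show that $F_n/\ell$ concentrates around a value that may depend on both scales.

\begin{proposition}\label{p:conc}
For every $\eta>0$ there is $K$ such that whenever $N\ge Kn$, there is $\vartheta\in[0,C_1]$ with
\[
\P\big(|F_n(\gamma)-\vartheta\ell(\gamma)|\le\eta q_N\text{ for all }\gamma\in\G(N)\big)\ge1-\eta.
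\]
\end{proposition}

\begin{proof}
Suppose that this fails along a sequence of pairs $(n,N)$ with $N/n\to\infty$. Fix a free ultrafilter on the sequence. Say that an event holds \emph{with high probability} if its probability tends to $1$ along the ultrafilter.

Let $\vartheta^+$ be the smallest and $\vartheta^-$ the largest number such that for every $\delta>0$, with high probability,
\begin{equation}\label{e:opt}
\vartheta^-\ell(\gamma)-\delta q_N\le F_n(\gamma)\le\vartheta^+\ell(\gamma)+\delta q_N\qquad\text{for all }\gamma\in\G(N).
\end{equation}
The extremes are attained because $\max\ell(\gamma)/q_N$ is tight. By Lemma \ref{l:compare} and \eqref{e:exists}, $0\le\vartheta^-\le\vartheta^+\le C_1$. It suffices to show that $\vartheta^-=\vartheta^+$, since this contradicts the choice of the sequence. So suppose that $g=(\vartheta^+-\vartheta^-)/2>0$.

Call a bubble \emph{low} if its core satisfies $F_n\le(\vartheta^+-g)\ell$, and \emph{high} otherwise. For an integer $L\ge4$, apply Proposition \ref{p:pattern} with $p=p_0/2$ and $R=N/L$. For each $L$, the ultrafilter selects one of the two classes. Fix a class that is selected for infinitely many $L$, and consider only those $L$.

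Call $x\in R\Z^2$ good if the event of Proposition \ref{p:pattern} holds around $x$, and every open path in $B(x,3R)$ of diameter at least $\kappa R$ has length at least $cq_R$. For a small absolute constant $c$, this has probability at least $1-p_0$.

Let $\gamma\in\G(N)$, and let $x\in\Sigma_R(\gamma)$ be good. If $B(x,3R)$ contains neither endpoint of $\gamma$, then $\gamma$ contains the core of a bubble of the selected class in $B(x,3R)$. This core has length at least $cq_R$. The condition on the endpoints excludes at most $98$ points. Of the remaining points, we can keep a fraction $1/49$ whose boxes are disjoint.

Now fix $\delta>0$, and apply \eqref{e:half}, \eqref{e:boxes} and Lemma \ref{l:compare} with $s=R$. For large $L$, the following holds with probability at least $1-C_\delta/L$. Every $\gamma\in\G(N)$ contains at most $CL^2$ disjoint cores of the selected class, of total length
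\begin{equation}\label{e:cores}
\ell_*\ge c_1\ell(\gamma)-\delta q_N.
\end{equation}
Here $c_1>0$ does not depend on $\delta$ or $L$.

The rest of $\gamma$ consists of at most $CL^2$ subpaths. They belong to $\G(N)$, so \eqref{e:opt} applies to them, with $\delta/(CL^2)$ in place of $\delta$. If the selected class is low, subadditivity gives
\[
F_n(\gamma)\le\vartheta^+\ell(\gamma)-g\ell_*+\delta q_N\le(\vartheta^+-c_1g)\ell(\gamma)+(1+g)\delta q_N.
\]
If it is high, we use Lemma \ref{l:add} with $r=N$, all $x_i=0$, and an arbitrarily small error. This gives
\[
F_n(\gamma)\ge\vartheta^-\ell(\gamma)+g\ell_*-2\delta q_N\ge(\vartheta^-+c_1g)\ell(\gamma)-(2+g)\delta q_N.
\]
In either case the final inequality does not involve $L$, and it holds for all $\gamma\in\G(N)$ with limiting probability at least $1-C_\delta/L$. Letting $L\to\infty$, it holds with high probability. Since $\delta$ was arbitrary, this contradicts the optimality of $\vartheta^+$ or of $\vartheta^-$.
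\end{proof}

Concentration at one scale now propagates to all larger scales.

\begin{proof}[Proof of \eqref{e:lln}]
Fix $\delta>0$, and let $\eta>0$ be small. Take $K$ large enough for Proposition \ref{p:conc} and Lemma \ref{l:add}. Put $r=Kn$, and let $\vartheta$ be the constant given by the proposition for $(n,r)$. We may assume that $N/r$ is large.

Write $\G(x,r)$ for the analogue of $\G(r)$ centered at $x\in r\Z^2$. Call $x$ good if $E(x)$ holds and $|F_n-\vartheta\ell|\le\eta q_r$ on $\G(x,r)$. A point is bad with probability at most $2\eta$.

Let $V(x)$ be the largest value of $q_r^{-1}\sum_i(F_n(\gamma_i)+C_1\ell(\gamma_i))$ over edge-disjoint families of paths in $\G(x,r)$ with diameters at least $r$. Each such path has $F_n\le CK^2q_r$. Let $\mathcal B$ be the event that Lemma \ref{l:compare} fails around $x$, at scales $n,r$ and with error $q_r$. Then
\[
V(x)\le2C_1Y(x,r)/q_r+J(x,r)\big(1+CK^2\ind_{\mathcal B}\big).
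\]
Since $\P(\mathcal B)\le C_aK^{-a}$ for every $a$, all moments of $V(x)$ are bounded uniformly in $n$ and $K$. Hence the variables
\[
W_x=2\eta J(x,r)+V(x)\ind\{x\text{ is bad}\}
\]
satisfy $\|W_x\|_4\le C\eta^{1/8}$, with $C$ absolute. Also, $W_x$ is determined by $B(x,4r)$.

Let $\gamma\in\G(N)$ have diameter at least $r$, and cut it into $r$-pieces. A piece assigned to $x$ belongs to $\G(x,r)$. Bound $F_n(\gamma)$ from above by subadditivity, and from below by applying Lemma \ref{l:add} to the pieces at good points. This gives
\[
|F_n(\gamma)-\vartheta\ell(\gamma)|\le q_r\sum_{x\in\Sigma_r(\gamma)}W_x.
\]
By Lemma \ref{l:animal}, \eqref{e:boxes} and Lemma \ref{l:compare}, with probability at least $1-C(r/N)^a$ the right side is at most
\[
C\eta^{1/8}(\ell(\gamma)+q_N)+C(r/N)^{1/4}q_N
\]
for all such $\gamma$. For small $\eta$ and large $N/r$, this is at most $\delta(\ell(\gamma)+q_N)$. For paths of diameter less than $r$, the same conclusion follows from Corollary \ref{c:mod} with $t=(N/r)^{1/4}$ and Lemma \ref{l:compare}.

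We have proved \eqref{e:lln} with a constant $\vartheta_{n,\delta}$, independent of $N$, in place of $\theta_n$. Taking $N$ large and using \eqref{e:exists} shows that $|\vartheta_{n,\delta}-\vartheta_{n,\delta'}|\le C(\delta+\delta')$. So $\theta_n=\lim_{\delta\to0}\vartheta_{n,\delta}$ exists and satisfies \eqref{e:lln}. By Lemma \ref{l:compare}, $C_1^{-1}\le\theta_n\le C_1$.
\end{proof}

\section{Minkowski content}\label{s:content}

It remains to show that $\theta_n$ does not oscillate. We will express its limit points in terms of the CLE$_6$ metric. For this we need to exclude macroscopic near-ties. The proof compares the classical square root bound on the influences of a monotone function with the fact that $\beta>1$. In the next lemma, $d$ is graph distance in the open subgraph of the whole lattice.

\begin{lemma}\label{l:ties}
For every $\eta>0$ there is $\e>0$ such that the following holds for large $R$. Condition on any configuration outside $B(4R)$. Let $u,v$ be sites that are connected outside $B(4R)$, and let $t$ be the length of the shortest such connection. Then with conditional probability at least $1-\eta$, it is not the case that both
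\begin{equation}\label{e:tie}
d(u,v)\ge t-\e q_R\qquad\text{and}\qquad\min_{z\in B(R)}\big(d(u,z)+d(z,v)\big)\le t+\e q_R.
\end{equation}
\end{lemma}

\begin{proof}
All probabilities are conditional. Let $s=R/K$, where $K$ will be large, and take $\e$ so small that $4\e q_R<c_0q_s$ for large $R$. For $x\in s\Z^2\cap B(3R)$, let $O_x$ be the event that the annulus $A_x=B(x,4s)\setminus B(x,3s)$ contains an open circuit around $x$ of length at most $c_0q_s/2$.

We claim that $\P(O_x)\ge p_1$ for large $s$, where $p_1>0$ is absolute. First, a $2h\times h$ rectangle has a long open crossing of length at most $Cq_h$ with probability at least $c$. Indeed, RSW gives a crossing of the concentric $4h\times h/2$ rectangle, and we can shorten it using \eqref{e:cut} at scale $h/30$ and Lemma \ref{l:Y}. Now take $h=s/L$. Crossings of $O(L)$ such rectangles form a circuit in $A_x$ of length at most $CLq_h\le CL^{1-b}q_s$, where $b>1$. Fixing $L$ large and using FKG proves the claim.

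Define the increasing events
\[
I=\{d(u,v)<t-\e q_R\},\qquad I_x=\Big\{\min_{z\in B(x,s)}\big(d(u,z)+d(z,v)\big)\le t+\e q_R\Big\}.
\]
If $x$ is slow, then $I_x\cap O_x$ implies $I$. This is because a walk through $B(x,s)$ saves at least $c_0q_s/2$ steps by following the circuit instead.

Let $\mathcal F_x$ be generated by the sites outside $A_x$. It determines whether $x$ is slow, and it is independent of $O_x$. When $x$ is slow, FKG gives
\[
\P(I\cap O_x\mid\mathcal F_x)=\P((I\cup I_x)\cap O_x\mid\mathcal F_x)\ge\P(I\cup I_x\mid\mathcal F_x)\,\P(O_x).
\]
Otherwise, FKG still gives $\P(I\cap O_x\mid\mathcal F_x)\ge\P(I\mid\mathcal F_x)\P(O_x)$. Therefore
\begin{equation}\label{e:infl}
p_1\sum_x\P(I_x\setminus I,\ x\text{ slow})\le\Cov\Big(\ind_I,\sum_x\ind_{O_x}\Big)\le CK.
\end{equation}
The last step is Cauchy--Schwarz, since there are $O(K^2)$ events $O_x$ and their range of dependence is bounded.

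On the event \eqref{e:tie}, $I$ fails. Also, the optimal walk through $B(R)$ contains an open path $P\subset B(2R)$ from $B(R)$ to $\partial B(2R)$, and $I_x$ holds for every $x\in\Sigma_s(P)$. For large $K$, outside an event of probability $\eta/2$, every such path has at least $c_\eta q_R/q_s\ge c_\eta K^b$ slow points in $\Sigma_s(P)$. This follows from Lemma \ref{l:tight}(ii), Lemma \ref{l:compare} and \eqref{e:half}. By \eqref{e:infl}, the probability of \eqref{e:tie} is at most $\eta/2+C_\eta K^{1-b}$. Take $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cle} and of the convergence of $\theta_n$]
Fix $m$, and couple the configurations so that the convergence in Theorem \ref{t:DMMY} is almost sure. We work on the event that $\iota(X)$ misses the boundary. On this event the discrete clusters are eventually clusters of the whole lattice, so their geodesics belong to $\G(N)$. By symmetry, our results apply to clusters of either color.

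\medskip\noindent\textbf{Uniqueness of the image.}
For rational $z$ and $\rho>0$, let $\mathcal T$ be the set of pairs $(u,v)\in X^2$ with the following properties: $\|\iota(u)-\iota(v)\|>\rho$, the image of one geodesic from $u$ to $v$ meets the interior of $B(z,\rho)$, and the image of another misses $B(z,5\rho)$. Since $\iota_*\mu$ has no atoms, it suffices to show that each $\mathcal T$ is almost surely $\mu\otimes\mu$-null.

A geodesic of $X$ can be approximated, in image and in length, by concatenating short discrete geodesics. So for every $\e>0$, each pair in $\mathcal T$ has a neighborhood in which, for large $N$, all discrete pairs satisfy \eqref{e:tie} for the box of radius $R=\rho N$ centered at $Nz$.

Choose $\e$ from Lemma \ref{l:ties}. Two sites at distance more than $\rho N$ are connected with probability at most $C_\rho\alpha(N)^2$. So the expected number of such pairs in $\Lambda_N$ that satisfy \eqref{e:tie} is at most $C_\rho\eta N^4\alpha(N)^2$. Weak convergence and Fatou's lemma give $\E\,\mu\otimes\mu(\mathcal T)\le C_\rho\eta$. Now let $\eta\to0$.

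\medskip\noindent\textbf{Identification of the constant.}
Let $\theta'$ be the limit of $\theta_n$ along a subsequence. Fix an integer $K$, and put $N=Kn$ and $\e=1/K$. If the image $\Gamma_{uv}$ is unique, then rescaled discrete geodesics between approximations of $u$ and $v$ converge to it in the Hausdorff metric.

The area of the $\e$-neighborhood is continuous in this metric, and $q_n/q_N\to\e^\beta$. So by \eqref{e:lln}, outside an event of probability $C_\delta\e^2$,
\begin{equation}\label{e:limit}
\big|\e^{\beta-2}\area(\Gamma_{uv}^\e)-\theta'd(u,v)\big|\le\delta\,(d(u,v)+1)\qquad\text{for almost every }(u,v).
\end{equation}
This is a statement about the law of $X$ alone, and it holds for every limit point $\theta'$. By RSW and (P1), for some $m$ the gasket misses the boundary with positive probability. Comparing \eqref{e:limit} for two limit points, and letting $K\to\infty$ and then $\delta\to0$, shows that they agree. Hence $\theta_n\to\theta\in[C_1^{-1},C_1]$, which completes the proof of Theorem \ref{t:lln}.

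By the Borel--Cantelli lemma, almost surely \eqref{e:limit} holds for all large $K$. The area of $\Gamma_{uv}^\e$ is monotone in $\e$, so the limit along $\e=1/K$ extends to all $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:natural}]
The times $T_N$ are tight by Corollary \ref{c:mod}. The curves are equicontinuous in probability by the lower bound in Lemma \ref{l:tight}(ii).

Let $(T,\Gamma)$ be a subsequential limit. All subpaths of $\gamma_N$ belong to $\G(N)$. Apply \eqref{e:lln} with $n=\e N$ and let $N\to\infty$. As in \eqref{e:limit}, with probability at least $1-C_\delta\e^2$,
\[
\big|\e^{\beta-2}\area(\Gamma[s,t]^\e)-\theta(t-s)\big|\le\delta\,(T+1)\qquad\text{for all }0\le s\le t\le T.
\]
We conclude by Borel--Cantelli and monotonicity, as before.
\end{proof}

\section{Failure of conformal invariance}\label{s:notconf}

Let $A=(-L,L)\times(0,2L)\setminus[-1,1]\times[2,4]$. This is a large rhombus with a small hole near its bottom side. By RSW, $NA$ is crossed with probability bounded below uniformly in $L$ and $N$. We show that the shortest crossing reaches the top side too rarely to be conformally invariant.

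\begin{lemma}\label{l:far}
There are an integer $K$ and a constant $C$ such that for $L=K^{m+1}$, $m\ge1$, and large $N$, the probability that a shortest crossing of $NA$ goes above height $LN$ is at most $CL^{-3/2}$.
\end{lemma}

\begin{proof}
Take $K\ge10$ and $r_k=K^kN$. For $1\le k\le m$, let $A_k$ be the part of $B(r_{k+1})\setminus B(r_k)$ in the half-plane $x_2\ge0$. Call $k$ \emph{typical} if
\begin{itemize}
\item every open path $P\subset A_k$ of diameter at least $r_k$ has $d_U(P)\le Mq_{r_k}$, where $U=B(2r_{k+1})\setminus B(r_k/3)$;
\item every open radial crossing of $A_k$ has length at least $q_{r_k}/M$.
\end{itemize}
By \eqref{e:cut} and Lemmas \ref{l:Y} and \ref{l:tight}, we can make this as likely as we wish by taking $M$ large, given $K$. These events are independent along even indices, and along odd indices. So for suitable $M=M(K)$, the probability that more than $m/10$ indices are atypical is at most $K^{-2m}$. Choose $k_0$ so that $q_{r_{k'}}>M^2q_{r_k}$ whenever $k'\ge k+k_0$.

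Let $\gamma$ be a shortest crossing that goes above height $LN$, oriented away from the hole. Suppose that $k$ and some $k'\ge k+k_0$ are typical. We claim that the first crossing of $A_k$ by $\gamma$ is not connected inside $A_k$ to a site $y$ on the bottom line.

If it were, one of its two ends $w$ would be at distance at least $r_k$ from $y$. Then $w$ would be within graph distance $Mq_{r_k}$ of the outer boundary. But after $w$, the path $\gamma$ still has to cross $A_{k'}$, which takes more steps than this. The claim follows.

Consequently $A_k$ is crossed by three arms: one open, with a closed arm on each side. If at most $m/10$ indices are atypical, this happens for at least $0.9m-k_0$ values of $k$. By (P2) and independence, the probability of this is at most $2^m(CK^{-2})^{0.9m-k_0}$, with $C$ absolute. Choose $K$ so that $2(CK^{-2})^{0.9}\le K^{-3/2}$. Since $k_0$ does not depend on $m$, the lemma follows.
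\end{proof}

\begin{proof}[Proof of Theorem \ref{t:notconf}]
Let $\Gamma$ be a subsequential limit. By Lemma \ref{l:far}, it meets the top side of $A$ with probability at most $CL^{-3/2}$.

Suppose that its law is invariant, and map $A$ conformally to a round annulus. The image of $\Gamma$ meets the outer circle, and its law is rotation invariant. So it meets any arc of that circle with probability at least the normalized length of the arc.

For the image of the top side, this normalized length can be computed from the harmonic function $h$ on $A$ that equals $1$ on the hole and $0$ on the outer boundary. It is the flux of $h$ through the top side, divided by the total flux. The total flux is the Dirichlet energy of $h$, which is bounded uniformly in $L$.

By the maximum principle, $h$ is at least a constant times the Green's function of the large rhombus with pole at the center of the hole. So the flux through the top side is at least a constant times its harmonic measure from that point, which is at least $c/L$. We obtain $c/L\le CL^{-3/2}$, which is false for large $L$.
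\end{proof}

\section{Open problems}

Theorem \ref{t:cle} covers typical endpoints, and Theorem \ref{t:natural} covers limits of the geodesics selected by our tie-breaking rule.

\begin{problem}
Show that length equals $\theta^{-1}\Cont$ simultaneously for all geodesics of the CLE$_6$ metric, including those with exceptional endpoints and those that touch the boundary.
\end{problem}

\begin{problem}
Extend Theorem \ref{t:cle} to the CLE$_\kappa$ metrics of \cite{MY} for all $\kappa\in(4,8)$.
\end{problem}

\begin{problem}
Theorem \ref{t:notconf} concerns one annulus. Show that no conformal map between annuli, other than a similarity, preserves the limit law of the shortest crossing.
\end{problem}

\end{document}
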